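\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\def\la{\langle}
\def\ra{\rangle}
\def\ve{\mathbf e}
\let\vp=\varphi
\let\vr=\varrho

\begin{document}
\title[A contractive metric beyond Maxwellian molecules]
{A contractive metric and a comparison principle\\ for the homogeneous Boltzmann equation\\ beyond Maxwellian molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Maxwellian molecules, the homogeneous Boltzmann flow is non-expansive in the metrics of Tanaka and Toscani. We prove a result of this kind for true hard potentials. If the cross section is $|v-v_*|^\gamma b$, where $b$ has an angular singularity of order $2s<1$ and $0\le\gamma\le\gamma_0$, then the Zolotarev distance between any two measure valued solutions is non-increasing, and the convex order between them is preserved. This covers an interval of inverse power laws and allows any restitution coefficient in $(0,1]$. As an application, we prove the Ernst--Brito conjecture for these cross sections in three dimensions without assuming weak inelasticity: the self-similar cooling profile is unique, and it attracts every solution of finite energy other than a Dirac mass. The angular singularity is essential, since the comparison principle fails for every $\gamma>0$ when $b$ is bounded.
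\end{abstract}
\maketitle

\section{Introduction}\label{s1}

We study the Cauchy problem for the spatially homogeneous Boltzmann equation
\begin{equation}\label{bol}
\partial_tF_t=Q(F_t,F_t),\qquad F_t|_{t=0}=F_0,
\end{equation}
where $F_t$ is a probability measure on the velocity space $\RR^3$. The collision operator acts on a test function $\vp$ by
\[
\int\vp\,dQ(F,F)=\frac12\iint L_{v_*}\vp(v)\,dF(v)\,dF(v_*),
\]
\[
L_{v_*}\vp(v)=|v-v_*|^\gamma\int_{\bS^2}b(\cos\theta)\big\{\vp(v')+\vp(v_*')-\vp(v)-\vp(v_*)\big\}\,d\sigma .
\]
Here $\cos\theta=\sigma\cdot(v-v_*)/|v-v_*|$ and
\[
v'=v-\frac\kappa2\big(v-v_*-|v-v_*|\sigma\big),\qquad v_*'=v+v_*-v',\qquad \kappa=\frac{1+e}2 .
\]
The number $e\in(0,1]$ is the restitution coefficient, and $e=1$ gives the classical elastic equation. Note that $L_{v_*}\vp(v)$ is symmetric in $(v,v_*)$ and vanishes when $\vp$ is affine. On the angular factor we assume only the two-sided bound
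\begin{equation}\label{b}
\Lambda^{-1}\le\theta^{2+2s}\,b(\cos\theta)\le\Lambda\quad(0<\theta\le\pi),\qquad 0<s<\tfrac12 .
\end{equation}
For $e=1$, a repulsive force $r^{-p}$ with $p>3$ gives such a cross section, with $\gamma=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$. Maxwellian molecules correspond to $p=5$, and hard potentials to $p>5$.

For $k\ge2$, let $P_k$ be the set of probability measures with mean zero and finite moment of order $k$. As in \cite{MWY}, convergence in $P_k$ means convergence against all continuous functions of growth $O(1+|v|^k)$. For $0\le\gamma\le1$, a \emph{solution} is a curve
\[
F_t\in C([0,\infty),P_2)\cap C((0,\infty),P_{2+\gamma})
\]
that satisfies \eqref{bol} against test functions in $C_0^\infty(\RR^3)$. For $\gamma>0$, a solution exists for each $F_0\in P_2$; see \cite{LM} for $e=1$ and Lemma \ref{exist} below in general.

When $\gamma=0$ and $e=1$, the theory rests on contractive metrics. Tanaka \cite{Tanaka} proved that the quadratic Wasserstein distance between two solutions is non-increasing. By Bobylev's formula, the same holds for the Fourier distance
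\[
\|\hat F-\hat G\|_\alpha=\sup_{\xi\ne0}\frac{|\hat F(\xi)-\hat G(\xi)|}{|\xi|^\alpha}
\]
with $\alpha=2$; see \cite{GTW,TV}. Cannone--Karch \cite{CK} and Morimoto--Wang--Yang \cite{MWY} built the theory of infinite energy solutions on the corresponding estimates for $\alpha<2$, which carry a factor $e^{\lambda_\alpha t}$ with $\lambda_2=0$. All of these arguments use that the collision rate does not depend on the velocities.

For hard potentials, the stability estimates of \cite{DM,FM,LM,Hey} have constants depending on moments or norms of the solutions. To our knowledge, no metric has been shown to be non-expansive when $\gamma\ne0$, and no order between two solutions has been shown to be preserved. The comparison principle of \cite{GPV} is of a different nature, as it concerns a linear equation with frozen coefficients. The Fisher information was also long known to be monotone only for $\gamma=0$, until the works \cite{GS,ISV}. The purpose of this paper is to take the analogous step for distances between solutions.

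For $j=0,1$, set
\[
\cC_j=\{\vp\in C^{1,1}(\RR^3)\,;\,-jI\le\nabla^2\vp\le I\},\qquad
d_j(F,G)=\sup_{\vp\in\cC_j}\int\vp\,d(F-G),
\]
where $F,G\in P_2$. Then $d_1$ is Zolotarev's metric of order two \cite{Z}. The quantity $d_0$ measures the failure of the \emph{convex order}
\[
F\preceq G\quad\Longleftrightarrow\quad\int\vp\,dF\le\int\vp\,dG\ \text{ for all convex }\vp:\RR^3\to\RR .
\]
Indeed, a convex function is the increasing limit of its Moreau envelopes, which are multiples of elements of $\cC_0$. Hence $F\preceq G$ if and only if $d_0(F,G)=0$. Our first main result is the following.

\begin{theo}\label{main}
Let $e\in(0,1]$, $0<s<1/2$ and $\Lambda\ge1$. There is $\gamma_0=\gamma_0(e,s,\Lambda)\in(0,1]$ with the following property. If $b$ satisfies \eqref{b} and $0\le\gamma\le\gamma_0$, then any two solutions $F_t,G_t$ satisfy
\begin{equation}\label{contr}
d_j(F_t,G_t)\le d_j(F_\tau,G_\tau),\qquad 0\le\tau\le t,\quad j=0,1 .
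\end{equation}
In particular, $F_0\preceq G_0$ implies $F_t\preceq G_t$ for all $t\ge0$.
\end{theo}

\begin{rema}
The constant $\gamma_0$ is uniform for $s$ in compact subsets of $(0,1/2)$. For inverse power laws, the classical formula for the deflection angle (see \cite{Cer}) shows that $\Lambda$ is locally uniform in $p$. Thus the theorem applies to all forces $r^{-p}$ with $5\le p\le p_0$, for some $p_0>5$.
\end{rema}

The functions $|\xi|^{-2}\cos(\xi\cdot v+a)$ belong to $\cC_1$, and the centered Maxwellian $M_T$ of temperature $T$ is stationary when $e=1$. We therefore obtain a Fourier stability estimate with no growth factor, and a maximum principle for the temperature.

\begin{coro}
Under the assumptions of Theorem \ref{main}, we have $\|\hat F_t-\hat G_t\|_2\le d_1(F_0,G_0)$ for all $t\ge0$. If $e=1$, then for every $T>0$ the quantities $d_1(F_t,M_T)$, $d_0(F_t,M_T)$ and $d_0(M_T,F_t)$ are non-increasing. In particular, the inequalities $M_{T_1}\preceq F_t\preceq M_{T_2}$ hold for all $t>0$ if they hold for $t=0$.
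\end{coro}

We next turn to $e<1$, where the gas cools down. Ernst and Brito \cite{EB} conjectured that solutions approach a universal self-similar state. For Maxwellian molecules this was proved in \cite{BCT}. For hard spheres, Mischler and Mouhot proved that a self-similar profile exists \cite{MM1}, and that it is unique and attractive when $e$ is close to $1$ \cite{MM2}. For a one-dimensional model with small $\gamma>0$, uniqueness of the profile is proved in \cite{ABCLT}. We know of no result on uniqueness or attraction in three dimensions with $\gamma>0$ and strong inelasticity. Denote by $D_\lambda F$ the image of $F$ under $v\mapsto\lambda v$.

\begin{theo}\label{EB}
Let $e\in(0,1)$, let $b$ satisfy \eqref{b}, and let $0<\gamma\le\gamma_0(e,s,\Lambda)$. There exists $U\in P_4$, $U\ne\delta_0$, such that every solution with $F_0\ne\delta_0$ satisfies
\[
D_{t^{1/\gamma}}F_t\longrightarrow U\quad\text{in $P_2$ as $t\to\infty$},
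\]
and the left-hand side is non-decreasing in $t$ for the convex order. The curve $D_{(1+t)^{-1/\gamma}}U$ is a solution. Moreover, if a solution consists of dilates of one measure $V\ne\delta_0$, then $V$ is a dilate of $U$.
\end{theo}

In particular, $t^{2/\gamma}\int|v|^2dF_t$ increases to a positive limit that does not depend on $F_0$. This is Haff's law with a universal constant.

Theorem \ref{main} does not follow from the case $\gamma=0$ by a continuity argument. As the next result shows, it is false for arbitrarily small $\gamma<0$, and also for arbitrarily small $\gamma>0$ if the angular singularity is removed.

\begin{prop}\label{sharp}
Let $e=1$, and assume one of the following:
\begin{itemize}
\item[(i)] $b$ satisfies \eqref{b} and $-1<\gamma<0$;
\item[(ii)] $b$ satisfies \eqref{b} and $1-s<\gamma\le1$;
\item[(iii)] $b\ge0$ is bounded, $\int b\,d\sigma>0$ and $0<\gamma\le1$.
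\end{itemize}
Then there are finitely supported measures $F_0\preceq G_0$ such that, for any weak solutions $F_t,G_t\in C([0,\infty),P_2)$ with these data, $F_t\preceq G_t$ fails for all small $t>0$.
\end{prop}

\begin{rema}
Our proof gives a small value of $\gamma_0$. We do not determine the optimal value, which is at most $1-s$ when $e=1$. By (iii), the comparison principle is false for elastic hard spheres. The Ernst--Brito conjecture for hard spheres with general $e$ is not settled here.
\end{rema}

The proof starts from the observation that the difference of two solutions solves a linear equation, whose adjoint generator is an average of the operators $L_{v_*}$. It is then enough to show that each $L_{v_*}$ is tangent to the cone of convex functions. Criteria of this type are known for linear jump diffusions \cite{ET}. Here the derivatives of $|v-v_*|^\gamma$ produce terms of order $\gamma$ with no sign, while the nonnegative term coming from $\gamma=0$ is degenerate. The main work is an inequality for convex functions that overcomes this degeneracy.

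The paper is organized as follows. That inequality is proved in Section \ref{s2}. Theorem \ref{main} and Proposition \ref{sharp} are proved in Section \ref{s3}, and Theorem \ref{EB} in Section \ref{s4}.

\section{An inequality for convex functions}\label{s2}

In this section $\vp\in C^\infty(\RR^3)$ is convex. The constants $c,C>0$, and those implicit in $\lesssim$ and $\sim$, depend only on $e,s,\Lambda$. We put $\nu=\frac12-s>0$.

Take $v_*=0$ and $v=\ve_3$, and set
\[
u=\sin^2\frac\theta2,\qquad\vr=\sqrt{u(1-u)},\qquad\beta(u)=4\pi b(1-2u)\sim u^{-1-s}.
\]
For fixed $u$, the velocities $v_*'$ and $v'$ run over the circles
\[
x^i(u,\omega)=\kappa\vr\,\omega+z_i\ve_3,\qquad z_1=\kappa u,\quad z_2=1-\kappa u,
\]
where $\omega$ is a horizontal unit vector. Write $\la\cdot\ra_i$ for the mean over $\omega$ on the $i$-th circle. It is a function of $u$, and a prime on a function of $u$ denotes $d/du$.

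The circles sweep out spheres $\Sigma_i=\partial B_i$ of diameter $\kappa$, and $u=0$ corresponds to the poles $0\in\Sigma_1$ and $\ve_3\in\Sigma_2$. Since $\kappa>1/2$, the spheres share the circle $u=u_*:=1/(2\kappa)<1$. For the same reason, the point $o=\ve_3/2$ satisfies $B(o,2r_0)\subset B_1\cap B_2$ for some $r_0>0$. Let $\mathbf n$ be the outer normal of $\Sigma_i$ and $\Pi$ the projection on the tangent plane. The tangent vector $\tau_i=\partial_ux^i$ has length $\kappa/(2\vr)$.

Fix $\alpha,\mu\ge0$ with $\alpha^2+\mu^2=1$, and introduce the linear vector field
\[
X=\mu x+\alpha Jx,\qquad Jx=x_3\ve_1-x_1\ve_3 .
\]
Define
\[
\Gamma[\psi]=\int_0^1\beta\,\big\{\la\psi\ra_1+\la\psi\ra_2-\psi(0)-\psi(\ve_3)\big\}\,du,\qquad
\Gamma_0=\Gamma[\vp],\quad\Gamma_1=\Gamma[X\cdot\nabla\vp],
\]
so that $\Gamma_0=L_0\vp(\ve_3)$. We also use the nonnegative quantities
\[
a_i=\la|\Pi\nabla^2\vp\,X|\ra_i,\qquad h_i=\la\operatorname{tr}(\Pi\nabla^2\vp)\ra_i,
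\]
\[
\cA=\sum_i\int_0^1u^{-\frac12-s}a_i\,du,\qquad Y=\sum_i\int_0^1\la x_2\partial_2\vp\ra_i\,du .
\]
Here $\la x_k\partial_k\vp\ra_i\ge0$ for $k=1,2$, because $\partial_k\vp$ is non-decreasing in $x_k$.

\begin{prop}\label{key}
For $\frac12\le\vartheta\le2$, we have
\[
\cR:=2\mu(\Gamma_1-\mu\Gamma_0)+(\alpha^2+\vartheta\mu^2)\Gamma_0\ \ge\ c\sum_i\int_0^1u^{-s}h_i\,du-C(\cA+\alpha^2Y).
\]
\end{prop}

By continuity we may assume $\alpha,\mu>0$. Adding an affine function to $\vp$ changes nothing, so we also assume $\vp(o)=0$ and $\nabla\vp(o)=0$. Then $\vp\ge0$. Set
\[
m_i=\la\vp\ra_i,\quad p_i=\la\omega\cdot\nabla\vp\ra_i\ge0,\quad c_i=\la\partial_3\vp\ra_i,\quad w_i=\la|\nabla\vp|\ra_i,
\]
\[
E=x\cdot\nabla\vp-\vp+\vp(0)\ge0,\qquad E_i=\la E\ra_i .
\]
These functions are related by
\begin{equation}\label{mE}
m_i'=\kappa\vr'p_i+z_i'c_i,\qquad E_i=\kappa\vr\,p_i+z_ic_i-m_i+\vp(0).
\end{equation}
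We measure the size of $\vp$ by $S=S_0+S(1/2)$, where
\[
S_0=\sum_i\int_{B_i}\Delta\vp\,dx,\qquad S(\lambda)=\sum_i\int_0^{\lambda^2}u^{-s}\big(u^{-\frac12}p_i+|c_i|\big)du,
\]
and its distance from cones with vertex $0$ by
\[
S_E=\int_0^1\big(u^{-1-s}E_1+u^{-s}E_2\big)du .
\]
Finally, let $g(u)=\int_u^1\beta\lesssim u^{-s}(1-u)$. Then
\begin{equation}\label{ibp}
\Gamma[\psi]=\sum_i\int_0^1g\,\la\psi\ra_i'\,du .
\end{equation}
We prove Proposition \ref{key} after four lemmas.

\begin{lemm}\label{size}
For each fixed compact subset $K$ of the interior of $B_i$,
\begin{equation}\label{int}
\sup_K(\vp+|\nabla\vp|)+\int_0^1w_i\,du\lesssim\int_{B_i}\Delta\vp\,dx .
\end{equation}
Moreover, for $0<\lambda\le1/2$,
\begin{equation}\label{size2}
|\Gamma_0|+\sum_i\int_0^1u^{-s}\big(w_i+(1-u)|m_i'|+h_i\big)du\lesssim S,\qquad
\int_0^{\lambda^2}u^{-1-s}E_1\,du\lesssim S(\lambda).
\end{equation}
\end{lemm}

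\begin{proof}
Since $|\nabla^2\vp|\le\Delta\vp$, the Poincar\'e inequality gives an affine function $l$ with $\|\vp-l\|_{W^{2,1}(B_i)}\lesssim\int_{B_i}\Delta\vp$. The interior Lipschitz norm of the convex function $\vp-l$ is bounded by its $L^1$ norm. Evaluating at $o$ therefore bounds $l$, and \eqref{int} follows with the help of the trace theorem.

The tangent plane of $\vp$ at $x$ lies below $\vp$ on $B(o,r_0)$. Hence $r_0|\nabla\vp(x)|\le CS_0+(x-o)\cdot\nabla\vp(x)$, which gives $w_i\lesssim S_0+p_i+|c_i|$. Together with \eqref{mE}, \eqref{ibp} and \eqref{int}, this proves the bounds for $w_i$, $m_i'$ and $\Gamma_0$. The formula for the Laplace--Beltrami operator on $\Sigma_i$ yields
\[
h_i=4\kappa^{-2}(\vr^2m_i')'+4\kappa^{-1}\la\mathbf n\cdot\nabla\vp\ra_i ,
\]
and one integration by parts gives the bound for $h_i$. The last inequality follows from $E_1\le\sqrt u\,p_1+u|c_1|+\int_0^u|m_1'|$ and Fubini's theorem.
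\end{proof}

The next lemma says that $\Gamma_0$ is coercive on functions close to cones.

\begin{lemm}\label{coer}
We have $\Gamma_0\ge cS-CS_E$.
\end{lemm}

\begin{proof}
Put $q_i=(m_i-\vp(0))/z_i$, $r_i=\kappa\vr/z_i$ and $q_*=q_2(0)=\vp(\ve_3)-\vp(0)$. By \eqref{mE},
\begin{equation}\label{q}
q_i'=r_i'p_i+\frac{z_i'}{z_i^2}E_i,\qquad c_i=q_i-r_ip_i+\frac{E_i}{z_i}.
\end{equation}
Here $r_1'=-1/(2u\vr)$. On $(0,\frac12]$ we have $z_2\ge\frac12$ and $r_2'\ge0$, and on $(0,\frac14]$ we have $r_2'\gtrsim u^{-1/2}$. Set
\[
S_P=\int_0^1u^{-s}\vr^{-1}p_1\,du+\int_0^{1/4}u^{-\frac12-s}p_2\,du .
\]

We first claim that, for $0<\varepsilon\le1/4$ and $0\le z\le1$,
\begin{equation}\label{axis}
\vp(z\ve_3)-\vp(0)-zq_*\ge-C(\varepsilon^sS+\varepsilon^{-1}S_E).
\end{equation}
Indeed, convexity gives
\begin{equation}\label{tang}
\vp(y)-\vp(0)\ge y\cdot\nabla\vp(x)-E(x)\qquad(x,y\in\RR^3),
\end{equation}
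and hence $\vp(z\ve_3)-\vp(0)\ge zc_2(u)-E_2(u)$. By \eqref{q}, we have $c_2(u)\ge q_*-4\int_0^uE_2-2\sqrt u\,p_2(u)$ for $u\le\frac14$. Averaging over $0<u<\varepsilon$ proves the claim.

Since $z_1+z_2=1$, we can write
\[
\Gamma_0=\int_0^1\beta\,\big\{z_1(q_1-q_1(1))+z_1(q_1(1)-q_*)+z_2(q_2-q_*)\big\}\,du .
\]
In the first term, and in the third term on $(0,\frac12)$, we insert \eqref{q} and use Fubini's theorem. We have $\int_0^u\beta z_1\sim u^{1-s}$ and $\int_u^{1/2}\beta z_2\lesssim u^{-s}$, with the reverse of the last inequality for $u\le\frac14$. So these parts contribute at least $cS_P-CS_E$. To the remaining parts we apply \eqref{axis}, using Jensen's inequality $m_i\ge\vp(z_i\ve_3)$. Thus
\[
\Gamma_0\ge cS_P-C\varepsilon^sS-C\varepsilon^{-1}S_E .
\]
The lemma follows with $\varepsilon$ small, once we show that $S\lesssim S':=S_P+S_E$.

By \eqref{q} and Fubini's theorem, $\int_0^1u^{-s}|c_1-q_1(1)|\,du\lesssim S'$. The divergence theorem then gives
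\[
\int_{B_1}\Delta\vp\,dx=\pi\kappa^2\int_0^1\big\{2\vr\,p_1+(2u-1)(c_1-q_1(1))\big\}du\lesssim S' .
\]
By \eqref{int}, we get $\int_0^1w_1\lesssim S'$, and therefore $|q_1(1)|+\int_0^1u^{-s}|c_1|\lesssim S'$. Since $0\le m_i\le w_i$, we also have $\vp(0)=m_1(0)\le\int_0^1(m_1+|m_1'|)\lesssim S'$.

If $\kappa=1$, then $B_2=B_1$. If $\kappa<1$, the set $\frac{1-\kappa}2\Sigma_2$ is a compact subset of the interior of $B_1$. In this case, for $x\in\Sigma_2$, apply \eqref{tang} with $y$ in a small fixed ball around $\frac{1-\kappa}2x$. Using \eqref{int} and $x\cdot\nabla\vp(x)\ge-\vp(0)$, we obtain $|\nabla\vp(x)|\lesssim E(x)+S'$. In both cases,
\[
\int_{B_2}\Delta\vp\,dx\lesssim\int_0^1w_2\,du\lesssim S'.
\]
Consequently $\sup_{u\le1/4}m_2\lesssim\int_0^{1/4}(m_2+|m_2'|)\lesssim S'$. The second identity in \eqref{q} now gives $\int_0^{1/4}u^{-s}|c_2|\lesssim S'$, which completes the proof.
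\end{proof}

In the next two lemmas we use the function
\[
\Psi=X\cdot\nabla\vp-\mu\vp+\mu\vp(0)=\mu E+\alpha Jx\cdot\nabla\vp ,
\]
whose differential is
\begin{equation}\label{dPsi}
d\Psi=\nabla^2\vp(X,dx)+\alpha\,\Omega,\qquad\Omega=\partial_1\vp\,dx_3-\partial_3\vp\,dx_1 .
\end{equation}

\begin{lemm}\label{first}
We have
\begin{equation}\label{G1}
\mu|\Gamma_1-\mu\Gamma_0|\lesssim\cA+\alpha S+\int_0^{1/4}u^{-1-s}E_1\,du .
\end{equation}
If $\mu\ge1/2$ and $0<\lambda\le1/2$, then
\begin{equation}\label{SE}
S_E\lesssim S(\lambda)+\cA+\frac\alpha\lambda S .
\end{equation}
\end{lemm}

\begin{proof}
Put $\Psi_i=\la\Psi\ra_i$, $\zeta_i=\la\omega_1\partial_3\vp\ra_i$ and $H_i=\la\nabla^2\vp(X,\tau_i)\ra_i$. Then $|H_i|\lesssim a_i/\vr$, and \eqref{dPsi} gives
\begin{equation}\label{Psii}
\Psi_i'=H_i+\alpha z_i'\la\partial_1\vp\ra_i-\alpha\kappa\vr'\zeta_i .
\end{equation}
Since $\Gamma_1-\mu\Gamma_0=\Gamma[\Psi]$, it follows from \eqref{ibp} and \eqref{size2} that
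\[
|\Gamma_1-\mu\Gamma_0|\lesssim\cA+\alpha S+\alpha|N_1|+\alpha|N_2|,\qquad N_i=\int_0^1g\,\vr'\zeta_i\,du .
\]

To estimate $N_1$, let $\chi$ be a smooth cutoff equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Put $k(u)=\chi(u)\int_0^ug\vr'$. As $s<1/2$, this is well defined, and $|k|+u|k'|\lesssim u^{1/2-s}$. We have
\[
N_1=\int_0^1k'\zeta_1\,du+O(S)=-\int_0^1k\,\zeta_1'\,du+O(S).
\]
The definition of $X$ shows that
\[
\alpha\kappa\vr\,\zeta_1'=\mu E_1'+\alpha\kappa u\la\partial_1\vp\ra_1'-H_1 .
\]
Multiply this by $k/\vr$ and integrate, moving the derivatives in the first two terms on the right onto the weights. There is no boundary term, since $E_1=O(u)$. We find that $\alpha|N_1|$ is bounded by the right-hand side of \eqref{G1}.

For $N_2$, observe that on $\Sigma_2$ we have $X=\alpha\ve_1+\mu\ve_3+O(\sqrt u)$ and $\mathbf n=\ve_3+O(\sqrt u)$. Hence $X\cdot\mathbf n\ge\mu/2$ for $u\le c_0\mu^2$, with a small $c_0>0$. In this region, $\mu\ve_3$ is the sum of a bounded multiple of $X$ and a bounded tangent vector. Since $\zeta_2'=\la\omega_1\nabla^2\vp(\ve_3,\tau_2)\ra_2$, we get
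\[
\mu|\zeta_2'|\lesssim u^{-1/2}(a_2+h_2)\qquad(u\le c_0\mu^2).
\]
Now take $k(u)=\chi(u/(c_0\mu^2))\int_0^ug\vr'$. Then $\mu|g\vr'-k'|\lesssim u^{-s}$, so that
\[
\mu|N_2|\lesssim S+\mu\int_0^1|k\,\zeta_2'|\,du\lesssim S+\cA .
\]
This proves \eqref{G1}.

For \eqref{SE}, we use
\[
|\Psi_i'|\lesssim\frac{a_i+\alpha w_i}\vr,\qquad|\Psi_1-\mu E_1|\lesssim\alpha\sqrt u\,w_1,\qquad|\Psi_2-\mu E_2|\lesssim\alpha w_2 .
\]
Integrate $\Psi_1'$ starting from a point of $[\lambda^2/2,\lambda^2]$, and average over this point. By \eqref{size2},
\begin{align*}
|\Psi_1(u_*)|+\int_{\lambda^2}^1u^{-1-s}|\Psi_1|\,du
&\lesssim\int_{\lambda^2/2}^{\lambda^2}u^{-1-s}|\Psi_1|\,du+\int_{\lambda^2/2}^1u^{-s}(1-u)|\Psi_1'|\,du\\
&\lesssim S(\lambda)+\cA+\frac\alpha\lambda S .
\end{align*}
Since $\Psi_2(u_*)=\Psi_1(u_*)$, we also have
\[
\int_0^1u^{-s}|\Psi_2|\,du\lesssim|\Psi_1(u_*)|+\int_0^1u^{1-s}(1-u)|\Psi_2'|\,du\lesssim|\Psi_1(u_*)|+\cA+\alpha S .
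\]
Returning from $\Psi_i$ to $E_i$, and using \eqref{size2} on $(0,\lambda^2)$, we obtain \eqref{SE}.
\end{proof}

The last lemma exploits the rotational part of $X$. The point is that $\Omega$ is not closed, and its integral against suitable exact forms has a sign when $\vp$ is convex.

\begin{lemm}\label{pole}
We have $S_0\lesssim\cA/\alpha+Y$. Furthermore, for every $\eta>0$ there are $\lambda_\eta\in(0,\frac12]$ and $C_\eta$ such that
\begin{equation}\label{polar}
S(\lambda)\le\eta S+C_\eta\frac\lambda\alpha\,\cA\qquad(0<\lambda\le\lambda_\eta).
\end{equation}
\end{lemm}

\begin{proof}
Orient $\Sigma_i$ by the outer normal. If $k\in W^{1,1}(\Sigma_i)$, then $\int_{\Sigma_i}dk\wedge d\Psi=0$. Hence \eqref{dPsi} gives
\begin{equation}\label{stokes}
\alpha\Big|\int_{\Sigma_i}dk\wedge\Omega\Big|\le\int_{\Sigma_i}|dk|\,|\Pi\nabla^2\vp\,X| .
\end{equation}
For $k=x_2$, the integral on the left equals $\int_{B_i}(\partial_1^2\vp+\partial_3^2\vp)\,dx$. Also $\sum_i\int_{B_i}\partial_2^2\vp\,dx=2\pi\kappa Y$. This proves the first assertion. We prove \eqref{polar} in two steps.

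\emph{Step 1: the normal derivative.} Near the pole $u=0$, the sphere $\Sigma_i$ is a graph over $y=(x_1,x_2)$, $|y|\le r_0$. The function $\partial_3\vp$ is non-decreasing in $x_3$, and it is $O(S_0)$ at $(y,\frac12)$ by \eqref{int}. So on this cap we have
\[
f:=(-1)^i\partial_3\vp+CS_0\ge0 .
\]
Let $K\ge2$ and $2K\lambda\le r_0$. Let $\tilde\chi$ be a smooth non-increasing cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $k=x_2\,\varpi(|y|)$ on the cap and $k=0$ elsewhere, where
\[
\varpi(r)=r^{-2s}\Big(1+\frac r\lambda\Big)^{-\nu}\tilde\chi\Big(\frac r{K\lambda}\Big).
\]
The azimuthal derivative of $k$ is $x_1\varpi$, and $\int\partial_2k\,dy=0$. Therefore
\[
\int_{\Sigma_i}dk\wedge\Omega=\int f\,\partial_2k\,dy+2\pi\kappa\int\varpi\,\la x_1\partial_1\vp\ra_i\,du\ \ge\ \int f\,\partial_2k\,dy .
\]
Since $\varpi'\le0$ and $1-2s-\nu=\nu$, we have
\[
\partial_2k\ge\varpi+|y|\varpi'\ge\nu\varpi-CK^{-\nu}|y|^{-2s}.
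\]
The right-hand side of \eqref{stokes} is at most $CK\lambda\cA$, and $\int|y|^{-2s}f\,dy\lesssim S$ by \eqref{size2}. As $|c_i|\le\la f\ra_i+CS_0$, we conclude that
\begin{equation}\label{step1}
\int_0^{2\lambda^2}u^{-s}|c_i|\,du\lesssim(K^{-\nu}+\lambda)S+K\frac\lambda\alpha\,\cA .
\end{equation}

\emph{Step 2: the horizontal derivative.} Let $M\ge2$, $\lambda\le1/(4M)$ and $u\le2\lambda^2$. The point that divides the segment from the pole to $x^i(M^2u,\omega)$ in the ratio $\vr(u)/\vr(M^2u)\le\sqrt2/M$ lies on the vertical line through $x^i(u,\omega)$, at distance at most $2Mu$ from it. We use convexity along the segment and along the vertical line, and average over $\omega$. This gives
\[
m_i(u)-m_i(0)\le\frac2M\,|m_i(M^2u)-m_i(0)|+2Mu\,|c_i(u)| .
\]
By \eqref{size2}, we have $\int_0^{1/2}u^{-1-s}|m_i-m_i(0)|\,du\lesssim S$. Hence
\[
\int_0^{2\lambda^2}u^{-1-s}(m_i-m_i(0))\,du\le CM^{2s-1}S+2M\int_0^{2\lambda^2}u^{-s}|c_i|\,du .
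\]
Now integrate the first identity in \eqref{mE} against $(u^{-s}-(2\lambda^2)^{-s})_+$. Since $p_i\ge0$, the last inequality and \eqref{step1} yield
\[
S(\lambda)\lesssim M^{2s-1}S+M(K^{-\nu}+\lambda)S+MK\frac\lambda\alpha\,\cA .
\]
We obtain \eqref{polar} by choosing $M$ large, then $K$ large, and then $\lambda_\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By \eqref{size2}, it suffices to show that $\cR\ge cS-C(\cA+\alpha^2Y)$. Since $\frac12\le\alpha^2+\vartheta\mu^2\le2$, Lemma \ref{coer} and \eqref{G1} give
\[
\cR\ge cS-C(S_E+\alpha S+\cA).
\]
Let $\eta\in(0,\frac12)$ and suppose that $\alpha\le\alpha_0:=\eta\lambda_\eta$. Then $\mu\ge\frac12$, and we can apply \eqref{SE} and \eqref{polar} with $\lambda=\alpha/\eta$. We get
\[
S_E+\alpha S\le C\eta S+C_\eta'\cA .
\]
Fixing $\eta$ small enough settles the case $\alpha\le\alpha_0$.

Now let $\alpha\ge\alpha_0$. By \eqref{int}, we have $S\le S(\lambda)+C_\lambda S_0$. We take $\lambda=\lambda_{1/2}$, and Lemma \ref{pole} gives $S\lesssim\cA+\alpha^2Y$. On the other hand, $|\cR|\lesssim S+\cA$ by \eqref{size2} and \eqref{G1}. Therefore $\cR\ge S-C(\cA+\alpha^2Y)$, and the proof is complete.
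\end{proof}

\section{Proofs of Theorem \ref{main} and Proposition \ref{sharp}}\label{s3}

\subsection{Preservation of convexity}
If $\nabla^2\vp$ is bounded, the expression in braces in the definition of $L_{v_*}\vp$ is $O(\theta|v-v_*|^2)$. Since $s<1/2$, the function $L_{v_*}\vp(v)$ is then continuous in $(v,v_*)$, and
\begin{equation}\label{Lb}
|L_{v_*}\vp(v)|\lesssim\|\nabla^2\vp\|_{L^\infty}|v-v_*|^{2+\gamma}.
\end{equation}
For $R>0$ and $0<\delta<\frac12$, let $L^{R,\delta}$ be the operator obtained from $L_{v_*}$ by restricting the angular integral to $u>\delta$ and replacing $r^\gamma$ by
\[
\Phi(r)=\big(r^{-1/2}+R^{-1/2}\big)^{-2\gamma}\le\min\{r^\gamma,R^\gamma\}.
\]
For $0\le\gamma\le1$, a direct computation gives
\begin{equation}\label{Phi}
r\Phi'=\tilde\gamma\,\Phi,\qquad r^2\Phi''=\tilde\gamma(\vartheta-2)\Phi,
\end{equation}
where $\tilde\gamma=\gamma/(1+\sqrt{r/R})$ and $\vartheta=\frac12+\tilde\gamma+\frac12(1+\sqrt{r/R})^{-1}\in[\frac12,2]$. Put $\beta_\delta=\int_\delta^1\beta\,du$ and $\varepsilon=(R^\gamma\beta_\delta)^{-1}$.

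\begin{lemm}\label{convex}
There is $\gamma_0(e,s,\Lambda)\in(0,1]$ such that, if $0\le\gamma\le\gamma_0$ and $0\le\nabla^2\vp\le2I$, then
\[
\nabla^2\big(\vp+\varepsilon L^{R,\delta}\vp\big)\ge-\eta I,\qquad\eta=C\varepsilon R^\gamma\delta^\nu ,
\]
in the sense of distributions.
\end{lemm}

\begin{proof}
By mollification we may assume that $\vp$ is smooth, and by translation that $v_*=0$. As $L^{R,\delta}\vp$ is continuous, it is enough to bound its second derivative at points $v\ne0$ in each unit direction $\ell$. Rotating, and replacing $\vp$ by $|v|^{-2}\vp(|v|\,\cdot)$, we reduce to
\[
v=\ve_3,\qquad\ell=\alpha\ve_1+\mu\ve_3,\qquad\alpha,\mu\ge0 .
\]
In this reduction $\Phi$ is replaced by $\Phi(|v|\,\cdot)$, which still satisfies \eqref{Phi} and is bounded by $R^\gamma$.

Let $v_t=\ve_3+t\ell$. Define a linear map $A_t$ by $A_t=(1+t\mu)I+t\alpha J$ on the plane $x_2=0$, and $A_t\ve_2=|v_t|\ve_2$. It is a similarity that sends $\ve_3$ to $v_t$. Therefore
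\[
L^{R,\delta}\vp(v_t)=\Phi(|v_t|)\,\Gamma^\delta[\vp\circ A_t],
\]
where a superscript $\delta$ indicates that the $u$-integral is restricted to $(\delta,1)$. At $t=0$, we have $\dot A_tx=X$ and $\ddot A_tx=\alpha^2x_2\ve_2$, while the first two derivatives of $|v_t|$ are $\mu$ and $\alpha^2$. With \eqref{Phi}, this gives the identity
\begin{equation}\label{ident}
\partial_\ell^2L^{R,\delta}\vp(\ve_3)=\Phi\,\big\{T-\beta_\delta\,\partial_\ell^2\vp(\ve_3)+\tilde\gamma\,\cR^\delta\big\},
\end{equation}
where
\[
T=\sum_i\int_\delta^1\beta\,\big\la\nabla^2\vp(X,X)+\alpha^2x_2\partial_2\vp\big\ra_i\,du\ge0 .
\]

Since $\nabla^2\vp$ is bounded, the integrands of $\Gamma_0$, $\Gamma_1$, $\cA$ and $Y$ are $O(u^{-1/2-s})$. Their integrals over $(0,\delta)$ are thus $O(\delta^\nu)$. Convexity gives $|\Pi\nabla^2\vp\,X|^2\le\nabla^2\vp(X,X)\operatorname{tr}(\Pi\nabla^2\vp)$. By the Schwarz inequality,
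\[
\cA\lesssim T^{1/2}\Big(\sum_i\int_0^1u^{-s}h_i\,du\Big)^{1/2}+\delta^\nu,\qquad\alpha^2Y\lesssim T+\delta^\nu .
\]
Proposition \ref{key} and Young's inequality now show that
\[
\cR^\delta\ge-C_*(T+\delta^\nu),\qquad C_*=C_*(e,s,\Lambda)\ge1 .
\]
Set $\gamma_0=1/C_*$. Then \eqref{ident} is at least $-R^\gamma(\beta_\delta\,\partial_\ell^2\vp+\delta^\nu)$, and the lemma follows from the choice of $\varepsilon$.
\end{proof}

All constants above are uniform for $s$ in compact subsets of $(0,\frac12)$, and hence so is $\gamma_0$.

\subsection{Contraction}
The elements of $\cC_j$ with $\vp(0)=0$ and $\nabla\vp(0)=0$ satisfy $|\vp|\le|v|^2/2$, and they form a compact set for locally uniform convergence. So the supremum defining $d_j$ is attained, and $d_j$ is continuous on $P_2\times P_2$.

\begin{lemm}\label{max}
Let $0\le\gamma\le\gamma_0$ and $F,G\in P_{2+\gamma}$. If $\vp\in\cC_j$ attains $d_j(F,G)$, then
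\[
\int L_{v_*}\vp\,d(F-G)\le0\qquad\text{for every }v_*\in\RR^3 .
\]
\end{lemm}

\begin{proof}
Put $W=|v|^2/2$ and $\psi=\vp+\varepsilon L^{R,\delta}\vp$. With $r=|v-v_*|$, we have
\begin{equation}\label{energy}
-L^{R,\delta}W=\kappa(1-\kappa)\Big(\int_\delta^1\beta u\,du\Big)\,r^2\Phi(r).
\end{equation}
This is a convex function of $v$ by \eqref{Phi}. Applying Lemma \ref{convex} to $jW+\vp$ and to $W-\vp$, we therefore obtain
\[
-(j+\eta)I\le\nabla^2\psi\le(1+\eta)I .
\]
Thus $(\psi+\eta W)/(1+2\eta)\in\cC_j$. Since $\vp$ is a maximizer,
\[
\int L^{R,\delta}\vp\,d(F-G)\le\frac\eta\varepsilon\Big(2d_j(F,G)-\int W\,d(F-G)\Big).
\]
Here $\eta/\varepsilon=CR^\gamma\delta^\nu$. We let $\delta\to0$ and then $R\to\infty$, using dominated convergence and the bound \eqref{Lb}, which also holds for $L^{R,\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By truncation, mollification and \eqref{Lb}, functions with bounded Hessian are admissible test functions for $t>0$. For such $\vp$, the symmetry of $L_{v_*}\vp(v)$ gives
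\[
\frac d{dt}\int\vp\,d(F_t-G_t)=\frac12\int\Big(\int L_{v_*}\vp\,d(F_t-G_t)\Big)\,d(F_t+G_t)(v_*),
\]
and the right-hand side is continuous in $t>0$.

Fix $t>0$, and let $\vp$ attain $d_j(F_t,G_t)$. By Lemma \ref{max}, the derivative above is nonpositive at time $t$. Hence, as $\tau\uparrow t$,
\[
d_j(F_t,G_t)-d_j(F_\tau,G_\tau)\le\int\vp\,d(F_t-G_t)-\int\vp\,d(F_\tau-G_\tau)\le o(t-\tau).
\]
So the continuous function $t\mapsto d_j(F_t,G_t)$ has nonpositive upper left derivative at each $t>0$. It is therefore non-increasing on $[0,\infty)$.
\end{proof}

\subsection{Counterexamples}

\begin{proof}[Proof of Proposition \ref{sharp}]
In each case, if $\vp$ is Lipschitz, then $L_{v_*}\vp(v)$ is continuous and $O(|v-v_*|^{1+\gamma})$. Thus $\vp$ is an admissible test function up to $t=0$.

Suppose that $\vp$ is convex and Lipschitz, that it vanishes or is affine on the half-line $\{r\ve_3\,;\,r\ge1\}$, and that $\Theta(r)=L_0\vp(r\ve_3)$ is not convex on $[1,\infty)$. Choose $r_\pm\ge1$, with midpoint $r$, such that $\Theta(r_-)+\Theta(r_+)<2\Theta(r)$. Set
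\[
F_0=(1-a)\delta_0+a\,\delta_{r\ve_3},\qquad G_0=(1-a)\delta_0+\frac a2\big(\delta_{r_-\ve_3}+\delta_{r_+\ve_3}\big).
\]
Then $F_0\preceq G_0$ and $\int\vp\,d(G_0-F_0)=0$, while
\[
\frac d{dt}\Big|_{t=0}\int\vp\,d(G_t-F_t)=\frac a2\big(\Theta(r_-)+\Theta(r_+)-2\Theta(r)\big)+O(a^2).
\]
This is negative for small $a>0$, and a common translation makes the means zero. It remains to exhibit $\vp$.

In case (i), take $\vp=|v|$. Then $\Theta=c\,r^{1+\gamma}$ with $c>0$, which is strictly concave.

In case (ii), take $\vp=(1-v_3)_+$. For large $r$,
\[
\Theta(r)=r^\gamma\int_0^1\beta\,\big\{(1-ru)_++(1-r+ru)_+-1\big\}du\le-r^\gamma\int_{1/r}^{1/2}\beta\,du\le-c\,r^{\gamma+s}.
\]
Since $\gamma+s>1$, the function $\Theta$ has no affine minorant, so it is not convex.

In case (iii), write $y=(v_1,v_2)$ and take, for small $\epsilon>0$,
\[
\vp=(1-v_3+\epsilon|y|)_+=1-v_3+\epsilon|y|+(v_3-1-\epsilon|y|)_+ .
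\]
Let $v=r\ve_3$ with $r\downarrow1$. At the post-collisional velocities the last term is at most $r-1$, and it vanishes outside a set of $u$ of measure $O((r-1)^2)$. As $\beta$ is bounded,
\[
\Theta(r)=2\epsilon\,r^{1+\gamma}\int_0^1\beta\vr\,du-r^\gamma(r-1)\int_0^1\beta\,du+O((r-1)^3).
\]
The coefficient of $(r-1)^2$ is $\gamma\int_0^1\beta\,\{\epsilon(1+\gamma)\vr-1\}\,du$, which is negative. Hence $\Theta$ is not convex.
\end{proof}

\section{Proof of Theorem \ref{EB}}\label{s4}

Write $\mathsf m_k(t)=\int|v|^kdF_t$. We first record the existence of solutions. The proof is the usual argument based on a Povzner inequality; compare \cite{LM,MM1}.

\begin{lemm}\label{exist}
Let $e\in(0,1]$, $0<\gamma\le1$, and let $b$ satisfy \eqref{b}. For every $F_0\in P_2$ there is a solution such that
\begin{equation}\label{m4}
\mathsf m_2(t)\le\mathsf m_2(0),\qquad\mathsf m_4(t)\le C\big(\mathsf m_2(0)^2+t^{-4/\gamma}\big),
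\end{equation}
where $C$ does not depend on $F_0$.
\end{lemm}

\begin{proof}
Let $r=|v-v_*|$, and expand the test function $|\cdot|^4$ around $v_*$. Since $|v'-v_*|^2+|v_*'-v_*|^2\le r^2$, the quartic term contributes at most $-cr^4$ to the angular integral. The other terms contribute $O(|v_*|r^3+|v_*|^2r^2)$. By symmetry and Young's inequality, the angular integral is at most
\[
-c\,r^4+C\min\{|v|,|v_*|\}^2\,r^2 .
\]
This bound is uniform under truncation to $u>\delta$ with $\delta\le\frac12$.

Suppose first that $F_0$ has compact support. For the bounded cross sections $\min\{r^\gamma,k\}\,b\,\mathbf 1_{u>1/k}$, the equation has a global solution by Picard iteration. This solution has mean zero and non-increasing energy, and it satisfies
\[
\frac d{dt}\mathsf m_4+c\iint\min\{r^\gamma,k\}\,r^4\,dF_t\,dF_t\le C\,\mathsf m_2\,\mathsf m_{2+\gamma}.
\]
So $\mathsf m_4$ is bounded on finite time intervals, uniformly in $k$. For $\vp\in C_0^\infty$, the bound $|L_{v_*}\vp|\lesssim r^{1+\gamma}$ gives equicontinuity in time. A subsequence thus converges in $C([0,T],P_3)$, for every $T$, to a solution.

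By Fatou's lemma and Jensen's inequality, $\mathsf m_{4+\gamma}$ is locally integrable in time for this solution. Hence $|v|^4$ is an admissible test function, and
\[
\frac d{dt}\mathsf m_4\le-c\,\mathsf m_{4+\gamma}+C\,\mathsf m_2\,\mathsf m_{2+\gamma}\le-c'\,\mathsf m_4^{1+\gamma/4}+C'\,\mathsf m_2(0)^{2+\gamma/2}.
\]
This implies \eqref{m4}.

A general $F_0$ is a limit in $P_2$ of compactly supported data. The bounds \eqref{m4} and the same equicontinuity allow us to pass to the limit for $t>0$. The limit is weakly continuous at $t=0$, and the energy inequality makes it continuous in $P_2$ there.
\end{proof}

From now on, $e<1$ and $0<\gamma\le\gamma_0$. By Theorem \ref{main}, the solution is unique. We denote it by $\cS_tF_0$. Then $\cS_t$ is a continuous, order preserving semigroup on $P_2$. The homogeneity of the cross section gives
\begin{equation}\label{scale}
\cS_tD_\lambda=D_\lambda\cS_{\lambda^\gamma t},\qquad\text{and in particular}\quad D_{t^{1/\gamma}}\cS_tF=\cS_1D_{t^{1/\gamma}}F .
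\end{equation}
Combining scaling with a comparison principle is a classical device for nonlinear diffusions, due to B\'enilan and Crandall \cite{BC}. Theorem \ref{main} makes it available here.

\begin{proof}[Proof of Theorem \ref{EB}]
\emph{Step 1: existence of a limit.} The computation in \eqref{energy} and Jensen's inequality give $\frac d{dt}\mathsf m_2\le-c\,\mathsf m_2^{1+\gamma/2}$. Thus $\mathsf m_2(t)\le Ct^{-2/\gamma}$ for all initial data. Applying \eqref{m4} from time $1/2$, we see that $\cS_1P_2$ has bounded fourth moments. It is therefore relatively compact in $P_2$.

If $F$ has mean zero and $\lambda\le\lambda'$, then $D_\lambda F\preceq D_{\lambda'}F$ by Jensen's inequality. By Theorem \ref{main}, the family $\cS_1D_\lambda F$ is non-decreasing in $\lambda$. Integrals against elements of $\cC_0$ determine a measure, so this family has a limit $U[F]\in P_4$ as $\lambda\to\infty$. In view of \eqref{scale},
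\[
D_{t^{1/\gamma}}\cS_tF\ \text{ increases to }\ U[F]\quad\text{in }P_2 .
\]
It follows that $U[\cS_\tau F]=U[F]$ for every $\tau>0$.

\emph{Step 2: the limit does not depend on the datum.} Suppose that $F$ is not supported in a plane. We claim that
\begin{equation}\label{dom}
d_0(G,D_\lambda F)\to0\quad\text{as }\lambda\to\infty,\qquad\text{for every }G\in P_2 .
\end{equation}
If not, there are $\epsilon>0$, $\lambda_k\to\infty$ and $\vp_k\in\cC_0$ with $0\le\vp_k\le|v|^2/2$ such that
\[
\int\vp_k\,dG\ge\epsilon+\int\vp_k\,dD_{\lambda_k}F .
\]
Let $\vp$ be a limit point of $\vp_k$. By monotonicity in $\lambda$, we get
\[
\int\vp\,dG\ge\epsilon+\int\vp\,dD_\lambda F\qquad\text{for all }\lambda>0 .
\]
So $\vp$ is convex, nonnegative and not constant. Hence $\vp\ge(\xi\cdot v-a)_+$ for some $\xi\ne0$ and $a\in\RR$. Since $F$ has mean zero and is not supported in a plane, it charges $\{\xi\cdot v>0\}$. Then $\int\vp\,dD_\lambda F\to\infty$, which is a contradiction.

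By \eqref{dom} and \eqref{contr}, we have $\cS_1G\preceq U[F]$ for every $G\in P_2$. Consequently $U[G]\preceq U[F]$ for every $G$. It follows that $U[F]$ is the same measure $U$ for all $F$ that are not supported in a plane.

Now let $F\ne\delta_0$ be arbitrary. Suppose that $\cS_1F$ is supported in a plane. As its mean is zero, this plane has the form $\xi\cdot v=0$. By the monotonicity in Step 1, $\int(\xi\cdot v)^2d\cS_tF=0$ for all $0<t\le1$. But if $v\ne v_*$ both lie in this plane, then $L_{v_*}(\xi\cdot v)^2>0$. The weak formulation therefore forces $\cS_tF=\delta_0$ for $0<t<1$, and so $F=\delta_0$, a contradiction. Thus $\cS_1F$ is not supported in a plane, and
\[
U[F]=U[\cS_1F]=U .
\]
Since $\cS_1F\preceq U$, we also have $U\ne\delta_0$.

\emph{Step 3: self-similarity.} Let $F\ne\delta_0$, $t>0$ and $\rho=(1+t)^{1/\gamma}$. By continuity of $\cS_t$ and \eqref{scale},
\[
\cS_tU=\lim_{\lambda\to\infty}\cS_{1+t}D_\lambda F=\lim_{\lambda\to\infty}D_{1/\rho}\,\cS_1D_{\rho\lambda}F=D_{1/\rho}U .
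\]
Finally, suppose that $F_t=D_{\lambda(t)}V$ is a solution, with $V\ne\delta_0$ and $\lambda(t)>0$. Then $D_{t^{1/\gamma}\lambda(t)}V\to U$ in $P_2$. Comparing second moments, we see that $t^{1/\gamma}\lambda(t)$ has a positive finite limit. Hence $V$ is a dilate of $U$, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCLT} R. Alonso, V. Bagland, J. A. Ca\~nizo, B. Lods and S. Throm, \emph{One-dimensional inelastic Boltzmann equation: stability and uniqueness of self-similar $L^1$-profiles for moderately hard potentials}, arXiv preprint.

\bibitem{BC} Ph. B\'enilan and M. G. Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981, 23--39.

\bibitem{BCT} A. V. Bobylev, C. Cercignani and G. Toscani, \emph{Proof of an asymptotic property of self-similar solutions of the Boltzmann equation for granular materials}, J. Stat. Phys. 111 (2003), 403--417.

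\bibitem{CK} M. Cannone and G. Karch, \emph{Infinite energy solutions to the homogeneous Boltzmann equation}, Comm. Pure Appl. Math. 63 (2010), 747--778.

\bibitem{Cer} C. Cercignani, \emph{The Boltzmann Equation and Its Applications}, Springer, 1988.

\bibitem{DM} L. Desvillettes and C. Mouhot, \emph{Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range interactions}, Arch. Ration. Mech. Anal. 193 (2009), 227--253.

\bibitem{ET} E. Ekstr\"om and J. Tysk, \emph{Convexity preserving jump-diffusion models for option pricing}, J. Math. Anal. Appl. 330 (2007), 715--728.

\bibitem{EB} M. H. Ernst and R. Brito, \emph{Scaling solutions of inelastic Boltzmann equations with over-populated high energy tails}, J. Stat. Phys. 109 (2002), 407--432.

\bibitem{FM} N. Fournier and C. Mouhot, \emph{On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate angular singularity}, Comm. Math. Phys. 289 (2009), 803--824.

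\bibitem{GTW} E. Gabetta, G. Toscani and B. Wennberg, \emph{Metrics for probability distributions and the trend to equilibrium for solutions of the Boltzmann equation}, J. Stat. Phys. 81 (1995), 901--934.

\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani, \emph{Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech. Anal. 194 (2009), 253--282.

\bibitem{GS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, Acta Math. 234 (2025).

\bibitem{Hey} D. Heydecker, \emph{Kac's process with hard potentials and a moderate angular singularity}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{ISV} C. Imbert, L. Silvestre and C. Villani, \emph{On the monotonicity of the Fisher information for the Boltzmann equation}, arXiv:2409.01183.

\bibitem{LM} X. Lu and C. Mouhot, \emph{On measure solutions of the Boltzmann equation, part I: moment production and stability estimates}, J. Differential Equations 252 (2012), 3305--3363.

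\bibitem{MM1} S. Mischler and C. Mouhot, \emph{Cooling process for inelastic Boltzmann equations for hard spheres, part II: self-similar solutions and tail behavior}, J. Stat. Phys. 124 (2006), 703--746.

\bibitem{MM2} S. Mischler and C. Mouhot, \emph{Stability, convergence to self-similarity and elastic limit for the Boltzmann equation for inelastic hard spheres}, Comm. Math. Phys. 288 (2009), 431--502.

\bibitem{MWY} Y. Morimoto, S. Wang and T. Yang, \emph{A new characterization and global regularity of infinite energy solutions to the homogeneous Boltzmann equation}, J. Math. Pures Appl. 103 (2015), 809--829.

\bibitem{Tanaka} H. Tanaka, \emph{Probabilistic treatment of the Boltzmann equation of Maxwellian molecules}, Z. Wahrsch. Verw. Gebiete 46 (1978), 67--105.

\bibitem{TV} G. Toscani and C. Villani, \emph{Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas}, J. Stat. Phys. 94 (1999), 619--637.

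\bibitem{Z} V. M. Zolotarev, \emph{Metric distances in spaces of random variables and their distributions}, Math. USSR Sb. 30 (1976), 373--401.

\end{thebibliography}

\end{document}
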